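\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eqr}[1]{(\ref{#1})}

\title[Morse theory for the Yamabe problem]{Morse theory for the Yamabe problem\\ without compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Yamabe functional violates the Palais--Smale condition and, from dimension $25$ on, even its set of critical points can be non-compact. The known proofs of the Morse inequalities for the Yamabe problem depend on compactness. We prove these inequalities in every dimension, with no condition on the Weyl tensor, by using the dynamics of the Yamabe flow in place of a priori estimates.

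The main step holds in an arbitrary conformal class: the metrics that flow to a solution of Morse index at least $k$ form a set of codimension $k$. It follows that a generic Yamabe flow has a stable limit. It also follows that, except on the round sphere, a conformal class with two minimizers contains a constant scalar curvature metric that is not a minimizer.
\end{abstract}

\maketitle

\section{Introduction}

The Yamabe flow is the negative gradient flow of the normalized total scalar curvature on a conformal class. Throughout, $M$ is a closed connected manifold of dimension $n\geq 3$ and all metrics are conformal to a fixed smooth metric $g_0$. The functional, which we call the energy, is
\begin{equation}
 E(g)=\Vol(g)^{-\frac{n-2}{n}}\int_M R_g\,dV_g\, ,
\end{equation}
and the flow is
\begin{equation}\label{e:flow}
 \partial_t g=-(R_g-r_g)\,g\, ,
\end{equation}
where $r_g$ is the average of the scalar curvature $R_g$. The flow preserves volume. Its fixed points are the critical points of $E$, that is, the metrics of constant scalar curvature. We refer to them as \emph{solutions}.

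The \emph{index} of a solution $g$ is the number of nonzero eigenvalues of $-\Delta_g$, counted with multiplicity, that are less than $\frac{R_g}{n-1}$. This is its Morse index for $E$. A solution is \emph{stable} if its index is zero, and it is \emph{nondegenerate} if $\frac{R_g}{n-1}$ is not a nonzero eigenvalue.

By the work of Yamabe, Trudinger, Aubin, \cite{Au}, and Schoen, \cite{S1}, the energy always has a minimizer. When the minimum is positive there can be many other solutions, \cite{S2}, \cite{P}. Schoen, \cite{S3}, proposed to count them by Morse theory. Since the Palais--Smale condition fails, he approached the count through the conjecture that the solutions form a compact set unless the class is that of the round sphere. Khuri, Marques and Schoen, \cite{KMS}, carried this out for $n\leq 24$. For $n\geq 25$ the compactness conjecture is false, by Brendle, \cite{B3}, and Brendle--Marques, \cite{BM1}. We will show that the count is nevertheless correct.

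\subsection{Counting solutions in every dimension}

Let $N_j\in\{0,1,\dots,\infty\}$ be the number of unit volume solutions of index $j$. Our main result is the following.

\begin{Thm}\label{t:morse}
Let $n\geq 3$ and $k\geq 0$. Suppose that the solutions of index at most $k$ are nondegenerate and that $N_j<\infty$ for $j<k$. Then
\begin{equation}\label{e:morse}
 \sum_{j=0}^k(-1)^{k-j}\,N_j\geq(-1)^k\, .
\end{equation}
In particular, if there are finitely many unit volume solutions $g_1,\dots,g_m$ and all are nondegenerate, then $\sum_i(-1)^{\ind(g_i)}=1$.
\end{Thm}

Nothing is required of the solutions of index greater than $k$. They may be degenerate, there may be uncountably many of them, and they may blow up. We make no claim when one of $N_0,\dots,N_{k-1}$ is infinite.

The earlier proofs of \eqr{e:morse} lower the exponent in the Yamabe equation, apply Morse theory to the subcritical problem, and pass to the limit. This requires a priori estimates for the subcritical solutions as well as for the critical ones, so it does not suffice to know that the Yamabe equation itself has finitely many solutions. Such estimates are due to Schoen, \cite{S3}, in the locally conformally flat case, and to Khuri--Marques--Schoen, \cite{KMS}, for $n\leq 24$. In higher dimensions they are known when the Weyl tensor satisfies $|W|+|\nabla W|>0$ everywhere, by Li--Zhang, \cite{LZ}, and Marques, \cite{Ma}. See the survey \cite{BM2}. As far as we know, \eqr{e:morse} was open for $n\geq 25$ in the absence of a condition on $W$.

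The method also produces solutions when no nondegeneracy is assumed. If the class is not that of the round sphere, then the unit volume minimizers form a finite polyhedron; see Lemma \ref{l:analytic}.

\begin{Thm}\label{t:min}
Suppose that $(M,g_0)$ is not conformally diffeomorphic to the round sphere and that the set $K$ of unit volume minimizers has more than one point. Then there is a solution that is not a minimizer and has index at most $\dim K+1$.
\end{Thm}

The bound is attained on $\Sph^1\times\Sph^{n-1}$ when the length of the circle is just past the first bifurcation. There $K$ is a circle and the only other solution, the product metric, has index two, \cite{S2}.

\subsection{Where most flow lines go}

We rely on the convergence of the Yamabe flow.

\begin{Thm}[Brendle, \cite{B1}, \cite{B2}]\label{t:brendle}
Every smooth solution of \eqr{e:flow} converges smoothly, as $t\to\infty$, to a metric of constant scalar curvature.
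\end{Thm}

The locally conformally flat case is due to Ye, \cite{Y}, and the case $n\leq 5$ is in \cite{B1}. For $n\geq 6$, the theorem is stated in \cite{B2} when $M$ is spin or the Weyl tensor nowhere vanishes to high order. The spin assumption is used there only to apply the positive mass theorem, which is now known in all dimensions, \cite{SY}, \cite{BW}. A reader who prefers to use \cite{B2} exactly as stated may assume that $M$ is spin. This includes the examples of \cite{B3} and \cite{BM1}, which are conformal classes on $\Sph^n$.

Theorem \ref{t:brendle} does not say which solution is the limit, and it gives no uniformity in the initial metric. To describe the limit, identify a function $w$ with the metric $e^{2w}g_0$. Fix $\alpha\in(0,1)$ and let $B$ be the closure of $C^\infty(M)$ in $C^{2,\alpha}(M)$, with norm $\|\cdot\|$. A closed set $F\subset B$ is a \emph{Lipschitz graph of codimension $k$} if there are a $k$-dimensional space $Y$ of smooth functions, a bounded projection $\Pi$ of $B$ onto $Y$, and a constant $\Lambda$ with
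\begin{equation}\label{e:graph}
 \|\Pi(v-w)\|\leq\Lambda\,\|(I-\Pi)(v-w)\|\quad\text{for all }v,w\in F\, .
\end{equation}
A set is \emph{$k$-thin} if it can be covered by countably many such graphs.

\begin{Thm}\label{t:thin}
For every conformal class and every $k\geq 1$, the set $Z_k\subset B$ of initial data whose Yamabe flow converges to a solution of index at least $k$ is $k$-thin.
\end{Thm}

\begin{Cor}\label{c:generic}
For a residual set of $b\in C^\infty(M)$, the flow starting at $e^{2b}g_0$ converges to a stable solution. More generally, let $g_\sigma$ be a smooth family of metrics in the class, parametrized by a compact manifold of dimension $d$. For a residual set of $b\in C^\infty(M)$, all of the flows starting at the metrics $e^{2b}g_\sigma$ converge to solutions of index at most $d$.
\end{Cor}

The rate of convergence to a given limit was analyzed by Carlotto, Chodosh and Rubinstein, \cite{CCR}. The local step in the proof of Theorem \ref{t:thin} is the invariant cone argument in a weak norm of Colding and Minicozzi, \cite{CM}, which follows Hirsch and Pugh, \cite{HP}. Pulling a local stable set back by a linearized flow with dense range is a technique from the theory of semilinear parabolic equations, \cite{H}; compare Sun and Xue, \cite{SX}, for mean curvature flow.

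\subsection{The heuristics of the count}

Consider the functions $-e^{-x^2}$ and $e^{-x^2}$ on $\RR$. Both violate the Palais--Smale condition. The first has a single minimum and satisfies \eqr{e:morse}. The second has a single maximum and does not. The difference is that every negative gradient line of the first function converges, while those of the second escape. That only escaping flow lines should affect the count is the principle behind Bahri's critical points at infinity, \cite{Ba}.

When all flow lines converge, the space is partitioned according to their limits. The piece belonging to a nondegenerate critical point of index $j$ is contractible and has codimension $j$. If the pieces are added one at a time, then each should contribute one generator in degree $j$. Atiyah and Bott, \cite{AB}, and Daskalopoulos, \cite{D}, treat the Yang--Mills functional on a surface in this way.

For the Yamabe functional there is no reason for the partition to be locally finite, even at bounded energy, and the pieces belonging to degenerate solutions need not be manifolds. Theorem \ref{t:thin} deals with both difficulties. It shows that a $k$-dimensional cycle can be moved off all of the pieces of index greater than $k$ at once, however they are arranged. Finitely many pieces remain, and these can be added one at a time.

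\section{Orbits that converge to unstable fixed points}\label{s:abstract}

This section concerns a general dynamical system; the Yamabe flow will enter in the next one. Let $B$ be a separable Banach space, $\cD\subset B$ a dense subspace, and $\Psi:B\to B$ a $C^1$ map. Thin sets are defined as in the introduction, with $Y\subset\cD$.

We call a fixed point $p$ of $\Psi$ \emph{$k$-unstable} if there are a continuous inner product on $B$, with norm $|\cdot|$, and a linear map $T:B\to B$ such that:
\begin{enumerate}
\item There is a subspace $B_1$ with $k\leq\dim B_1<\infty$ whose orthogonal projection $P$ commutes with $T$. Writing $P^\perp=I-P$, we have for some $\lambda>1$ and all $x\in B$ that
\[
 |TPx|\geq\lambda\,|Px|\quad\text{and}\quad|TP^\perp x|\leq|P^\perp x|\, .
\]
\item For each $\epsilon>0$ there is $\rho>0$ such that $|D\Psi(w)x-Tx|\leq\epsilon\,|x|$ whenever $\|w-p\|<\rho$ and $x\in B$.
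\item For all $w\in B$ and $j\geq 1$, the space $D\Psi^j(w)\,\cD$ is $|\cdot|$-dense in $B$.
\end{enumerate}
The inner product may depend on $p$, and $B$ need not be complete for it. The fixed point need not be isolated.

\begin{Pro}\label{p:abstract}
The set of $w\in B$ for which $\Psi^j(w)$ converges to a $k$-unstable fixed point is $k$-thin.
\end{Pro}

The proof has a local part and a global part. The local part says that two orbits that stay near $p$ cannot differ mainly in the expanding directions. This is the argument of \cite[Section 2]{CM}, which we include for completeness.

\begin{Lem}\label{l:cone}
Let $p$ be $k$-unstable. There is an open ball $O_p$ about $p$ such that the set
\[
 S_p=\{w\mid\Psi^j(w)\in O_p\text{ for all }j\geq 0\}
\]
satisfies $|P(v-w)|\leq|P^\perp(v-w)|$ for all $v,w\in S_p$.
\end{Lem}

\begin{proof}
Choose $\epsilon>0$ with $\lambda-2\epsilon>1+2\epsilon$, and let $O_p$ be the ball given by (2). For $v,w\in O_p$, put $d=v-w$ and $d'=\Psi(v)-\Psi(w)$. Integrating (2) along the segment from $w$ to $v$ gives $|d'-Td|\leq\epsilon|d|$. If $|Pd|>|P^\perp d|$, then $|d|\leq 2|Pd|$, so (1) yields
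\begin{equation}
 |Pd'|\geq(\lambda-2\epsilon)\,|Pd|>(1+2\epsilon)\,|Pd|\geq|P^\perp d'|\, .
\end{equation}
When $v,w\in S_p$ this can be iterated, and then $|\Psi^j(v)-\Psi^j(w)|\to\infty$. That is impossible, since $O_p$ is bounded for $|\cdot|$.
\end{proof}

The global part carries this inequality back to the initial data.

\begin{Lem}\label{l:pull}
If $p$ is $k$-unstable and $j\geq 1$, then $(\Psi^j)^{-1}(S_p)$ is $k$-thin.
\end{Lem}

\begin{proof}
Fix $w_*\in B$ and put $A=D\Psi^j(w_*)$. Let $\psi_1,\dots,\psi_k\in B_1$ be orthonormal. By (3), there are $y_1,\dots,y_k\in\cD$ such that
\[
 \Big|\sum_i a_i\,(Ay_i-\psi_i)\Big|\leq\tfrac14\,|a|\quad\text{for all }a\in\RR^k\, .
\]
Define $\theta(x)=|Px|-|P^\perp x|$, and note that $|\theta(x)-\theta(x')|\leq 2|x-x'|$. If $y=\sum a_iy_i$, then $\theta(Ay)\geq\frac12|a|$. Hence the $y_i$ span a $k$-dimensional space $Y$, and there is $c>0$ with
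\begin{equation}
 \theta(Ay)\geq c\,\|y\|\quad\text{for all }y\in Y\, .
\end{equation}
Let $\Pi$ be a bounded projection onto $Y$. Since $\Psi^j$ is $C^1$, there is an open ball about $w_*$ on which
\[
 |\Psi^j(v)-\Psi^j(w)-A(v-w)|\leq\tfrac c4\,\|v-w\|\, .
\]
Suppose that $v$ and $w$ lie in this ball and in $(\Psi^j)^{-1}(S_p)$. Write $v-w=y+z$ with $y=\Pi(v-w)$. By Lemma \ref{l:cone},
\begin{align*}
 0\geq\theta\big(\Psi^j(v)-\Psi^j(w)\big)
 &\geq\theta(Ay)-2\,|Az|-\tfrac c2\,(\|y\|+\|z\|)\\
 &\geq\tfrac c2\,\|y\|-C\,\|z\|\, .
\end{align*}
This is \eqr{e:graph}, and it persists on taking the closure. As $B$ is separable, countably many of these balls cover $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:abstract}]
The balls $O_p$ cover the set of $k$-unstable fixed points. By separability, countably many of them, $O_{p_i}$, already do. An orbit that converges to a $k$-unstable fixed point eventually remains in one of the $O_{p_i}$. Its starting point therefore lies in $(\Psi^j)^{-1}(S_{p_i})$ for some $i$ and $j$. Now apply Lemma \ref{l:pull}.
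\end{proof}

\subsection{Avoiding thin sets}

We next record the sense in which a $k$-thin set has codimension $k$. Here and below, homology is singular homology with coefficients in $\ZZ_2$.

\begin{Lem}\label{l:avoid}
Let $Z\subset B$ be $k$-thin, and let $\Sigma$ be a finite polyhedron or a compact smooth manifold with $\dim\Sigma<k$.
\begin{enumerate}
\item[(a)] Suppose that $f:\Sigma\to B$ is Lipschitz and that $F$ and $Y$ are as in \eqr{e:graph}. The set of $b\in B$ for which $b+f(\Sigma)$ meets $F$ is closed, and it meets each translate of $Y$ in a set of measure zero.
\item[(b)] Every continuous map $\Sigma\to B$ is a uniform limit of continuous maps that miss $Z$.
\item[(c)] If $U'\subset U$ are open in $B$ and $U\setminus U'\subset Z$, then $H_j(U,U')=0$ for $j<k$.
\end{enumerate}
\end{Lem}

\begin{proof}
The set in (a) is $F-f(\Sigma)$, which is closed because $f(\Sigma)$ is compact. Fix $b\in B$. If $y,y'\in Y$ and both $b+y+f(\sigma)$ and $b+y'+f(\sigma')$ lie in $F$, then \eqr{e:graph} gives $\|y-y'\|\leq C\dist(\sigma,\sigma')$. So the set of such $y$ is a Lipschitz image of a subset of $\Sigma$, and it has measure zero in $Y$.

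For (b), first approximate the map by a Lipschitz map $f$, using a partition of unity. By (a) and Baire's theorem, $b+f$ misses $Z$ for a dense set of $b$.

For (c), any class in $H_j(U,U')$ is the image of a class in $H_j(\Sigma,\Sigma')$ under a map $f:(\Sigma,\Sigma')\to(U,U')$, where $\Sigma$ is a finite polyhedron of dimension at most $j$ and $\Sigma'$ is a subpolyhedron. Let $f'$ be close to $f$ and miss $Z$. By compactness, the linear homotopy from $f$ to $f'$ is a homotopy of maps into the pair $(U,U')$. Since $f'(\Sigma)\subset U\setminus Z\subset U'$, the class vanishes.
\end{proof}

\section{The dynamics of the Yamabe flow}\label{s:dyn}

We now put the Yamabe flow in the setting of Section \ref{s:abstract}. The variation formulas used below are derived in the appendix.

\subsection{The Banach space $B$ and the map $\Psi$}

Let $B$ be the space from the introduction, which is separable, and let $\cD=C^\infty(M)$. For $g=e^{2w}g_0$, equation \eqr{e:flow} becomes
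\begin{equation}\label{e:w}
 \partial_tw=(n-1)\,e^{-2w}\Big(\Delta_{g_0}w+\frac{n-2}{2}\,|\nabla w|^2\Big)-\frac12\,e^{-2w}R_{g_0}+\frac12\,r_g\, .
\end{equation}
Its linearization along a flow $g(t)$ is $\partial_tf=\cL_{g(t)}f$, where
\begin{equation}\label{e:lin}
 \cL_gf=(n-1)\,\Delta_gf+R_g\,f+\int_M\beta_g\,f\,dV_g\, ,\qquad
 \beta_g=\frac{(n-2)R_g-n\,r_g}{2\Vol(g)}\, .
\end{equation}

The right side of \eqr{e:w} is an analytic map from $B$ to the closure of $C^\infty$ in $C^\alpha$. Its derivative is a uniformly elliptic operator plus an operator of rank one. The standard local theory, \cite{An}, \cite[Chapter 8]{Lu}, and Hamilton's long time existence theorem (see \cite{Y}) give the following.
\begin{enumerate}
\item[(F1)] Equation \eqr{e:w} defines a continuous semiflow $\phi:[0,\infty)\times B\to B$, and its flow lines are smooth for $t>0$.
\item[(F2)] Each $\phi_t$ is $C^1$. The function $f(t)=D\phi_t(w)f_0$ is the solution of the linearized equation with $f(0)=f_0$. It is continuous in $t$ with values in $B$, and $C^1$ with values in $C^\alpha$.
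\item[(F3)] Each point of $B$ has a neighborhood whose image under $\phi_1$ has compact closure in $B$.
\end{enumerate}
To see (F3), note that by (F1) the flow lines starting near a given point are uniformly bounded in $C^{2,\alpha}$ for $t\leq 1$. Differentiating \eqr{e:w} in space removes the nonlocal term, so the interior Schauder estimates bound them in $C^3$ at time one.

Set $\Psi=\phi_1$. By (F1) and Theorem \ref{t:brendle}, every flow line in $B$ converges in $B$ to a solution. Along a flow line,
\begin{equation}\label{e:mono}
 \frac{d}{dt}E(g)=-\frac{n-2}{2}\,\Vol(g)^{-\frac{n-2}{n}}\int_M(R_g-r_g)^2\,dV_g\, .
\end{equation}
In particular, $E(\Psi(w))=E(w)$ only when $w$ is a solution.

\subsection{The weak norm, the splitting and the map $T$}

Let $g$ be a solution of index at least $k\geq 1$, of any volume. We take $|\cdot|$ to be the norm of $L^2(g)$. Since $\beta_g=-R_g/\Vol(g)$, the operator $L=\cL_g$ is
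\begin{equation}\label{e:L}
 Lf=(n-1)\,\Delta_gf+R_g\,(f-\bar f)\, ,
\end{equation}
where $\bar f$ is the average of $f$. It is self-adjoint. It vanishes on constants and equals $R_g-(n-1)\mu$ on the eigenspace of $-\Delta_g$ with eigenvalue $\mu>0$.

Let $B_1$ be the sum of the positive eigenspaces of $L$, so that $\dim B_1=\ind(g)$, and let $T=e^{L}$. Property (1) follows from the spectral theorem. We verify (2) and (3) in the next two sections.

\section{The approximation property in $L^2$}

In this section the solution $g$ serves as the background metric, so it corresponds to $w=0$. A change of background is only a translation of $B$. Norms and integrals are taken with respect to $g$, and constants depend only on $g$.

\begin{Pro}\label{p:approx}
For each $\epsilon>0$ there is $\rho>0$ such that
\[
 |D\Psi(w)f_0-Tf_0|\leq\epsilon\,|f_0|\quad\text{whenever }\|w\|<\rho\text{ and }f_0\in B\, .
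\]
\end{Pro}

\begin{proof}
Let $\delta\in(0,1)$ be small. By (F1), if $\rho$ is small, then $w(t)=\phi_t(w)$ satisfies $\|w(t)\|_{C^2}\leq\delta$ for $t\leq 1$. The Laplacian of $g(t)=e^{2w(t)}g$ is
\[
 \Delta_{g(t)}f=e^{-2w(t)}\big(\Delta_gf+(n-2)\langle\nabla w(t),\nabla f\rangle\big)\, .
\]
The scalar curvature, the function $\beta$ and the volume form of $g(t)$ differ from those of $g$ by at most $C\delta$. The only second order term in $\cL_{g(t)}-L$ is $(n-1)(e^{-2w(t)}-1)\Delta_g$. Integrating it by parts, we obtain
\begin{equation}\label{e:pert}
 \Big|\int_Mh\,(\cL_{g(t)}-L)f\Big|\leq C\delta\,\|f\|_{H^1}\,\|h\|_{H^1}\, .
\end{equation}
Also, since $n-1\geq 2$,
\begin{equation}\label{e:coerc}
 \int_Mf\,Lf\leq-2\,\|f\|_{H^1}^2+C\,|f|^2\, .
\end{equation}

Let $f(t)=D\phi_t(w)f_0$. For small $\delta$, \eqr{e:pert} and \eqr{e:coerc} give $\frac12\frac{d}{dt}|f|^2\leq-\|f\|_{H^1}^2+C|f|^2$. By Gronwall's inequality,
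\begin{equation}\label{e:H1}
 \int_0^1\|f\|_{H^1}^2\,dt\leq C\,|f_0|^2\, .
\end{equation}
The difference $z=f-e^{tL}f_0$ vanishes at $t=0$ and solves $\partial_tz=Lz+(\cL_{g(t)}-L)f$. Therefore
\begin{align*}
 \frac12\frac{d}{dt}|z|^2&\leq-2\,\|z\|_{H^1}^2+C\,|z|^2+C\delta\,\|f\|_{H^1}\|z\|_{H^1}\\
 &\leq C\,|z|^2+C\delta^2\,\|f\|_{H^1}^2\, .
\end{align*}
Together with \eqr{e:H1}, this gives $|z(1)|\leq C\delta\,|f_0|$. Choose $\delta$ with $C\delta\leq\epsilon$.
\end{proof}

\section{The range of the linearized flow}

It remains to show that a variation of the initial metric can produce, up to a small error, any prescribed variation at a later time.

\begin{Pro}\label{p:dense}
For all $w\in B$ and $\tau>0$, the space $D\phi_\tau(w)\,C^\infty(M)$ is dense in $L^2(M)$.
\end{Pro}

By duality, this is a backward uniqueness statement. We use the Dirichlet quotient argument, \cite{BT}, which is unaffected by the nonlocal term.

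\begin{Lem}\label{l:back}
Let $g(s)$, $s\in[s_0,s_1)$, be a smooth family of metrics with $|\partial_sg|_{g}\leq C$, where $s_1<\infty$. Let $h$ be smooth with $h(s_0)\not\equiv 0$ and
\[
 \partial_sh=(n-1)\Delta_{g(s)}h+G\, ,\qquad\|G\|_{L^2}\leq C\,\|h\|_{L^2}\, .
\]
Then, on $[s_0,s_1)$, the $H^1$ norm of $h$ is bounded and its $L^2$ norm is bounded away from zero.
\end{Lem}

\begin{proof}
Use the inner product of $L^2(g(s))$, and set $\cA=-(n-1)\Delta_{g(s)}$, $H=|h|^2$ and $J=\langle\cA h,h\rangle=(n-1)\int|\nabla h|^2$. The variation of the metric contributes at most $CH$ to $|H'|$ and at most $CJ$ to $|J'|$. Thus
\[
 H'=-2J+2\langle G,h\rangle+O(H)\, ,\qquad J'=-2\,|\cA h|^2+2\langle G,\cA h\rangle+O(J)\, .
\]
As long as $H>0$, let $q=J/H$. Since $|\cA h-qh|^2=|\cA h|^2-qJ$, we get
\[
 q'\leq\frac{-2\,|\cA h-qh|^2+2\langle G,\cA h-qh\rangle}{H}+Cq\leq\frac{|G|^2}{2H}+Cq\leq C\,(1+q)\, .
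\]
Hence $q$ is bounded, and so is $|(\log H)'|\leq 2q+C$. It follows that $H$ stays between two positive constants on the whole interval and that $J$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dense}]
Let $g(t)$ be the flow starting at $w$. Suppose that $h_\tau\neq 0$ is orthogonal in $L^2(g(\tau))$ to $D\phi_\tau(w)\,C^\infty(M)$. Let $h$ solve the adjoint equation
\begin{equation}\label{e:adj}
 -\partial_th=(n-1)\Delta_gh+R_g\,h-\frac n2\,(R_g-r_g)\,h+\beta_g\int_Mh\,dV_g
\end{equation}
on $(0,\tau]$ with $h(\tau)=h_\tau$. This is a linear parabolic equation in $s=\tau-t$. Its solution is smooth for $0<t<\tau$ and continuous in $L^2$ at $t=\tau$.

Let $f(t)=D\phi_t(w)f_0$ with $f_0$ smooth. Since $\partial_t\,dV_g=-\frac n2(R_g-r_g)\,dV_g$, equations \eqr{e:lin} and \eqr{e:adj} show that $\int fh\,dV_{g(t)}$ is independent of $t$. Therefore
\begin{equation}\label{e:pair}
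 \int_Mf(t)\,h(t)\,dV_{g(t)}=0\quad\text{for }0<t\leq\tau\, .
\end{equation}
By (F1), the scalar curvature is bounded on $M\times[0,\tau]$. So Lemma \ref{l:back} applies on $[s_0,\tau)$ for small $s_0>0$. By Rellich's theorem, there are times $t_i\to 0$ such that $h(t_i)$ converges in $L^2$ to some $h_0\neq 0$. Passing to the limit in \eqr{e:pair} shows that $h_0$ is orthogonal to every smooth $f_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:thin} and Corollary \ref{c:generic}]
By Section \ref{s:dyn} and Propositions \ref{p:approx} and \ref{p:dense}, every solution of index at least $k$ is a $k$-unstable fixed point of $\Psi$. The theorem follows from Proposition \ref{p:abstract}.

For the corollary, write $g_\sigma=e^{2f(\sigma)}g_0$ and cover $Z_{d+1}$ by countably many Lipschitz graphs $F$ of codimension $d+1$. The associated spaces $Y$ consist of smooth functions. So Lemma \ref{l:avoid}(a) shows that, for each $F$, the set of smooth $b$ for which the image of $b+f$ meets $F$ is closed and nowhere dense in $C^\infty(M)$. The first assertion is the case where the parameter space is a point.
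\end{proof}

\section{The contribution of one solution}

From now on we remove dilations by fixing the volume. Let $X\subset B$ be the set of unit volume metrics, and define $\gamma:B\to X$ by
\[
 \gamma(w)=w-\tfrac1n\log\Vol(e^{2w}g_0)\, .
\]
The map $(x,a)\mapsto x+a$ is a homeomorphism from $X\times\RR$ to $B$, so $X$ is contractible. The set $X$ is closed and preserved by the flow, and $E\circ\gamma=E$. Adding a constant to the initial data only dilates the flow and rescales time. Hence each $Z_k$ is invariant under adding constants.

For $c\in\RR$ and a solution $p\in X$, define
\begin{align*}
 X_c&=\{w\in X\mid E(w)<c\}\, ,\\
 A_c&=\{w\in X\mid\phi_t(w)\in X_c\text{ for some }t\geq 0\}\, ,\\
 W_p&=\{w\in X\mid\phi_t(w)\to p\text{ as }t\to\infty\}\, .
\end{align*}
The set $A_c$ is open, and it consists of the points whose limit has energy less than $c$. The aim of this section is to prove the next proposition.

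\begin{Pro}\label{p:one}
Let $p\in X$ be a nondegenerate solution of energy $c$. Then $A_c\cup W_p$ is open in $X$, and
\[
 H_j(A_c\cup W_p,\,A_c)=\begin{cases}\ZZ_2&\text{if }j=\ind(p)\, ,\\ 0&\text{otherwise}\, .\end{cases}
\]
\end{Pro}

Other solutions may have energies that accumulate at $c$, so we cannot deform one sublevel set of $E$ onto another. We will only deform compact sets.

\subsection{Leaving a neighborhood of a solution}

The first lemma says that a flow line that starts close to an isolated solution can move away only after its energy has dropped below that of the solution. For later use we allow a compact set of solutions.

\begin{Lem}\label{l:trap}
Let $K\subset X$ be a compact set of solutions of energy $c$, and suppose that some neighborhood of $K$ contains no other solution of energy $c$. For each neighborhood $V$ of $K$ in $X$, there is a neighborhood $V'\subset V$ of $K$ such that
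\[
 \phi_t(V')\subset V\cup X_c\quad\text{for all }t\geq 0\, .
\]
\end{Lem}

\begin{proof}
Let $K_\rho=\{w\in X\mid\dist(w,K)\leq\rho\}$. Choose $\rho>0$ so small that $K_\rho\subset V$, that $K_\rho\setminus K$ contains no solution of energy $c$, and, using (F3), that $\Psi(K_\rho)$ has compact closure.

Suppose that the lemma fails. Then there are $w_i\to p\in K$ whose flow lines leave $K_\rho$ while their energy is still at least $c$. Let $t_i$ be the first time with $\dist(\phi_{t_i}(w_i),K)=\rho$. Since $p$ is fixed, (F1) gives $t_i\to\infty$. For large $i$, the points $v_i=\phi_{t_i-1}(w_i)$ therefore lie in $\Psi(K_\rho)$, and a subsequence converges to some $v\in X$. Moreover,
\[
 c\leq E(\Psi(v_i))\leq E(v_i)\leq E(w_i)\to c\, .
\]
By \eqr{e:mono}, $v$ is a solution of energy $c$. But $v=\Psi(v)$ has distance $\rho$ from $K$, contrary to the choice of $\rho$.
\end{proof}

\subsection{The sublevel set near a solution}

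The second lemma takes the place of the Morse lemma. The Hessian is controlled in $H^1$, on a neighborhood that is small in $B$.

\begin{Lem}\label{l:box}
Let $p\in X$ be a nondegenerate solution of energy $c$ and index $m$. Then $p$ is an isolated solution in $X$. It has a basis of nested open neighborhoods $V_\rho$ such that $H_j(V_\rho,V_\rho\cap X_c)$ is $\ZZ_2$ for $j=m$ and zero otherwise. The inclusions between these pairs induce isomorphisms.
\end{Lem}

\begin{proof}
Take $p$ as the background metric. The map $\gamma$ restricts to a homeomorphism from the space $B_0$ of functions in $B$ with mean zero onto $X$, and it preserves $E$. So we may work in $B_0$. The Hessian $Q=D^2E(0)$ is
\[
 Q(f,f)=2(n-2)\int_M\big((n-1)\,|\nabla f|^2-R\,f^2\big)\, .
\]
Split $w\in B_0$ as $x+y$, where $x$ lies in the $m$-dimensional sum $B_1$ of the positive eigenspaces of $L$, and $y$ is $L^2$-orthogonal to $B_1$. By nondegeneracy,
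\[
 [w]^2=Q(y,y)-Q(x,x)
\]
defines a norm on $B_0$ that is equivalent to the $H^1$ norm. Let $V_\rho=\{\|x\|<\rho,\ \|y\|<\rho\}$. By \eqr{e:hess}, if $\rho$ is small, then
\[
 \big|D^2E(w)(f,h)-Q(f,h)\big|\leq\tfrac14\,[f]\,[h]\quad\text{for }w\in V_\rho\, .
\]
Integrating along the segment from $0$ to $w$ gives
\begin{equation}\label{e:taylor}
 \big|DE(w)f-Q(w,f)\big|\leq\tfrac14\,[w]\,[f]\, ,\qquad\big|E(w)-c-\tfrac12Q(w,w)\big|\leq\tfrac18\,[w]^2\, .
\end{equation}
Taking $f=y-x$ shows that $DE(w)f\geq\frac34[w]^2$, so $0$ is the only solution in $V_\rho$. We also read off from \eqr{e:taylor} that:
\begin{itemize}
\item If $x=0$, then $E(w)\geq c$.
\item If $x\neq 0$ and $[y]\leq\frac12[x]$, then $E(w)-c\leq\frac58[y]^2-\frac38[x]^2<0$.
\item If $[y]\geq\frac12[x]$, then $DE(w)y\geq\big(1-\frac{\sqrt5}{4}\big)[y]^2\geq 0$.
\end{itemize}
Suppose that $E(x+y)<c$, so that $x\neq 0$. The function $s\mapsto E(x+sy)$ on $[0,1]$ is less than $c$ while $s[y]\leq\frac12[x]$, and it is nondecreasing afterwards. Hence it is less than $c$ on all of $[0,1]$. Shrinking $y$ to zero therefore deformation retracts the pair $(V_\rho,V_\rho\cap X_c)$ onto $(D_\rho,D_\rho\setminus\{0\})$, where $D_\rho$ is the open ball of radius $\rho$ in $B_1$. The lemma follows.
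\end{proof}

\begin{proof}[Proof of Proposition \ref{p:one}]
Choose a closed neighborhood of $p$ that contains no other solution. By Lemma \ref{l:trap}, if $V=V_\rho$ is small, then each flow line starting in $V$ either enters $X_c$ or stays in that neighborhood forever. In the second case its limit must be $p$. Thus $V\subset A_c\cup W_p$, and
\[
 A_c\cup W_p=A_c\cup\bigcup_{t\geq 0}\phi_t^{-1}(V)
\]
is open.

Apply Lemma \ref{l:trap} again to find $V'=V_{\rho'}\subset V$ with $\phi_t(V')\subset V\cup X_c$ for all $t$. Set $G=X_c\cup\bigcup_{t\geq 0}\phi_t(V')$. The inclusions
\[
 X_c\cup V'\subset G\subset X_c\cup V\subset A_c\cup W_p
\]
induce maps
\[
 H_*(X_c\cup V',X_c)\xrightarrow{\ i_1\ }H_*(G,X_c)\xrightarrow{\ i_2\ }H_*(X_c\cup V,X_c)\xrightarrow{\ i_3\ }H_*(A_c\cup W_p,A_c)\, .
\]
By excision and Lemma \ref{l:box}, $i_2\,i_1$ is an isomorphism.

We claim that $i_3\,i_2$ is also an isomorphism. Both $G$ and $A_c\cup W_p$ are forward invariant. Each point of $A_c\cup W_p$ has a neighborhood that some $\phi_t$ maps into the open set $X_c\cup V'\subset G$. So each compact subset of $A_c\cup W_p$ is mapped into $G$ by $\phi_t$ for all large $t$. Applied to cycles, this shows that $H_*(G)\to H_*(A_c\cup W_p)$ is onto. If a cycle $z$ in $G$ bounds in $A_c\cup W_p$, then $\phi_t(z)$ bounds in $G$ for large $t$, and it is homologous to $z$ in $G$. So the map is also one to one. The same argument applies to $X_c\subset A_c$, and the five lemma gives the claim.

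It follows that $i_2$ is both onto and one to one, and hence that $i_3$ is an isomorphism. Its domain is computed by excision and Lemma \ref{l:box}.
\end{proof}

\section{The topology of the conformal class}

We now combine Theorem \ref{t:thin} with the contractibility of $X$.

\subsection{The proof of Theorem \ref{t:morse}}

For a pair of spaces whose homology is finite dimensional in degrees at most $k$, set
\[
 \chi_k(U,U')=\sum_{j=0}^k(-1)^{k-j}\dim H_j(U,U')\, .
\]
If $U''\subset U'\subset U$ and $\chi_k$ is defined for $(U,U')$ and $(U',U'')$, then it is defined for $(U,U'')$ and
\begin{equation}\label{e:subadd}
 \chi_k(U,U'')\leq\chi_k(U,U')+\chi_k(U',U'')\, .
\end{equation}
Indeed, by the exact sequence of the triple, the right side minus the left side is the dimension of the kernel of $H_k(U',U'')\to H_k(U,U'')$. The homology in degrees above $k$ plays no role.

\begin{proof}[Proof of Theorem \ref{t:morse}]
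We may assume that $N_k<\infty$, since otherwise \eqr{e:morse} is trivial. Let $p_1,\dots,p_m\in X$ be the solutions of index at most $k$, ordered so that their energies satisfy $c_1\leq\dots\leq c_m$. Put $U_0=\emptyset$ and, for $1\leq i\leq m$,
\[
 U_i'=U_{i-1}\cup A_{c_i}\, ,\qquad U_i=U_i'\cup W_{p_i}\, .
\]
By Proposition \ref{p:one}, these are open sets, and
\begin{equation}\label{e:filt}
 \emptyset=U_0\subset U_1'\subset U_1\subset\dots\subset U_m'\subset U_m\subset X\, .
\end{equation}

First consider $(U_i,U_i')$. The limit of a point of $U_i'$ either has energy less than $c_i$ or is one of $p_1,\dots,p_{i-1}$. So $U_i'$ is disjoint from $W_{p_i}$, and the open sets $U_i'$ and $A_{c_i}\cup W_{p_i}$ cover $U_i$ and intersect in $A_{c_i}$. By excision and Proposition \ref{p:one},
\begin{equation}\label{e:cell}
 \chi_k(U_i,U_i')=(-1)^{k-\ind(p_i)}\, .
\end{equation}

Next consider $(U_i',U_{i-1})$. The limit of a point of $U_i'\setminus U_{i-1}$ is not $p_l$ for any $l<i$, because $W_{p_l}\subset U_{i-1}$. It is not $p_l$ for any $l\geq i$, because its energy is less than $c_i$. Hence $U_i'\setminus U_{i-1}\subset Z_{k+1}$. Similarly, $X\setminus U_m\subset Z_{k+1}$. Taking the product with $\RR$ turns these pairs into pairs of open subsets of $B$ with the same homology, and the differences still lie in $Z_{k+1}$. By Theorem \ref{t:thin} and Lemma \ref{l:avoid}(c),
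\begin{equation}\label{e:gap}
 H_j(U_i',U_{i-1})=0\quad\text{and}\quad H_j(X,U_m)=0\quad\text{for }j\leq k\, .
\end{equation}

Finally, $\chi_k(X,\emptyset)=(-1)^k$ because $X$ is contractible. Applying \eqr{e:subadd} along \eqr{e:filt} and using \eqr{e:cell} and \eqr{e:gap}, we obtain
\[
 (-1)^k\leq\sum_{i=1}^m(-1)^{k-\ind(p_i)}=\sum_{j=0}^k(-1)^{k-j}N_j\, .
\]
The last assertion of the theorem follows by using two consecutive values of $k$ that exceed all of the indices.
\end{proof}

\subsection{The proof of Theorem \ref{t:min}}

We need the following description of the minimizers. The finite dimensional reduction that it uses is standard; see \cite{CCR} and \cite{ENS}.

\begin{Lem}\label{l:analytic}
Suppose that $(M,g_0)$ is not conformally diffeomorphic to the round sphere. The set $K\subset X$ of minimizers is homeomorphic to a finite polyhedron. If $K$ is contractible, then it is a point.
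\end{Lem}

\begin{proof}
By \cite{Au} and \cite{S1}, the minimum $c$ of $E$ is less than that of the round sphere, and it is well known that $K$ is then compact in $C^\infty$. It is the zero set in $B$ of the analytic map $g\mapsto(R_g-c,\Vol(g)-1)$, whose derivative is Fredholm. By the analytic implicit function theorem, near each $p\in K$ the set $K$ is an analytic subset of a finite dimensional analytic submanifold $\Sigma_p$ of $B$.

Let $\Pi_l$ be the $L^2$ projection onto the first $l$ eigenfunctions of $\Delta_{g_0}$. For large $l$, it is injective on $T_p\Sigma_p$ and so embeds a neighborhood of $p$ in $\Sigma_p$. The same neighborhood works for all larger $l$. Cover $K$ by finitely many of these neighborhoods. The pairs of points of $K$ that do not lie in a common one form a compact set disjoint from the diagonal, so $\Pi_l$ separates all such pairs once $l$ is large. Thus $\Pi_l$ maps $K$ homeomorphically onto a compact real analytic subset of $\RR^l$.

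By \L ojasiewicz, \cite{Lo}, a compact real analytic set is homeomorphic to a finite polyhedron. By Borel and Haefliger, \cite{BH}, if its dimension is $d$, then its $d$-th homology with coefficients in $\ZZ_2$ is nonzero. So a contractible one has dimension zero and is a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:min}]
Let $d=\dim K$, and suppose that every solution that is not a minimizer has index at least $d+2$. We will show that $K$ is contractible, contradicting Lemma \ref{l:analytic}.

A finite polyhedron is an absolute neighborhood retract, so there are an open set $V\subset X$ containing $K$ and a retraction $\pi:V\to K$. Apply Lemma \ref{l:trap} with $c=\min E$, for which $X_c=\emptyset$. This gives an open neighborhood $V'$ of $K$ with $\phi_t(V')\subset V$ for all $t\geq 0$.

The inclusion $K\to B$ extends to the cone $CK$, which is a polyhedron of dimension $d+1$. By Theorem \ref{t:thin} and Lemma \ref{l:avoid}(b), the extension can be approximated by a map $f:CK\to B\setminus Z_{d+2}$. We take the approximation so close that
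\begin{equation}\label{e:hom}
 \gamma\big((1-s)\,x+s\,f(x)\big)\in V'\quad\text{for all }x\in K\text{ and }s\in[0,1]\, .
\end{equation}
Every flow line starting in $\gamma(f(CK))$ converges to a point of $K$. It therefore enters $V'$, and from then on it stays in $V$. By compactness, there is a time $t$ with $\phi_t(\gamma(f(CK)))\subset V$. So $\pi\circ\phi_t\circ\gamma\circ f$ maps $CK$ to $K$. Composing \eqr{e:hom} with $\pi\circ\phi_t$ shows that its restriction to $K$ is homotopic to the identity. Hence $K$ is contractible.
\end{proof}

\appendix

\section{The variation formulas}

All of the formulas come from
\begin{equation}\label{e:conf}
 R_{e^{2w}g}=e^{-2w}\big(R_g-2(n-1)\Delta_gw-(n-1)(n-2)|\nabla w|^2\big)
\end{equation}
and $dV_{e^{2w}g}=e^{nw}dV_g$. Equation \eqr{e:flow} says that $\partial_tw=-\frac12(R-r)$, which is \eqr{e:w}.

Let $\delta$ denote the derivative at $s=0$ along $e^{2sf}g$. Then
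\[
 \delta R=-2(n-1)\Delta_gf-2Rf\, ,\qquad\delta\Vol=n\int f\, ,\qquad\delta\int R\,dV=(n-2)\int Rf\, .
\]
It follows that $\delta r=2\int\beta_gf$, with $\beta_g$ as in \eqr{e:lin}. Hence $-\frac12\,\delta(R-r)=\cL_gf$. It also follows that
\begin{equation}\label{e:first}
 \delta E=(n-2)\,\Vol(g)^{-\frac{n-2}{n}}\int_M(R_g-r_g)\,f\,dV_g\, ,
\end{equation}
which gives \eqr{e:mono}. Differentiating \eqr{e:first} at a unit volume solution gives
\[
 D^2E(f,f)=-2(n-2)\int_Mf\,Lf\,dV_g\, .
\]

Finally, integrating \eqr{e:conf} by parts,
\[
 E(e^{2w}g)=\Big(\int_Me^{nw}\,dV_g\Big)^{-\frac{n-2}{n}}\int_Me^{(n-2)w}\big(R_g+(n-1)(n-2)|\nabla w|^2\big)\,dV_g\, .
\]
Both integrands are smooth functions of $(w,\nabla w)$. So the first and second derivatives of the two integrals are linear and bilinear forms on $H^1$, with coefficients that depend smoothly on $(w,\nabla w)$. For $\|w\|_{C^1}\leq 1$, we conclude that
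\begin{equation}\label{e:hess}
 \big|D^2E(w)(f,h)-D^2E(0)(f,h)\big|\leq C\,\|w\|_{C^1}\,\|f\|_{H^1}\,\|h\|_{H^1}\, .
\end{equation}

\end{document}
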